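\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\na}{\nabla}
\newcommand{\St}{{\rm St}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\Cz}{C_{\rm zip}}
\newcommand{\ov}{\overline}

\begin{document}

\title[The weights of mod $p$ automorphic forms]
{The Steinberg module and the weights of mod $p$ automorphic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the cone of weights of automorphic forms on the stack of
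$G$-zips, for every reductive group and every cocharacter, in terms of
tensor product multiplicities in characteristic zero. We then prove the cone
conjecture of Goldring and Koskivirta in odd characteristic for a class of
data of tube type, which includes the Siegel and the orthogonal Shimura
varieties. In particular, for $n\ge2$ and $p$ odd, a positive multiple of
$\kappa$ is the weight of a nonzero mod $p$ Siegel modular form of degree $n$
if and only if $\kappa$ is the spectrum of $pAA^*-A^*A$ for some complex
$n\times n$ matrix $A$.
\end{abstract}

\maketitle

\section{Introduction}

The special fibre $X$ of a Shimura variety of Hodge type, at a prime $p$ of
good reduction, carries vector bundles $\cV_\la$ indexed by the dominant
weights of a Levi subgroup $L$ of a reductive group $G$. Their sections are
the mod $p$ automorphic forms. Let $C_X$ be the set of weights $\la$ for which
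a nonzero form exists. This set depends on $p$. For instance, there are mod
$p$ Siegel modular forms of weight $(p,0,\ldots,0,-1)$, while no such weight
occurs in characteristic zero.

The bundles $\cV_\la$ are pulled back along a smooth morphism \cite{Zh} from
$X$ to the stack of $G$-zips of Pink, Wedhorn and Ziegler \cite{PWZ}. The
weights of the sections on this stack form a subset $\Cz$ of $C_X$. The
\emph{cone conjecture} of Goldring and Koskivirta \cite{GK1} asserts that the
two sets span the same cone. It is stated more generally for proper schemes
$X$ that are smooth over the stack.

The conjecture has been proved for Hilbert modular varieties \cite{DK,GK1},
for Siegel modular varieties of degree $2$ and (when $p\ge5$) of degree $3$,
and for some further groups, mostly unitary and of small rank \cite{GK1,GK3}.
Upper bounds for $C_X$ in arbitrary rank were obtained in \cite{GK4,K2}. The
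cone spanned by $\Cz$ has itself been computed only in small rank and for the
data of Hasse type \cite{K1,GK3,IK2}. To our knowledge, neither cone was known
for Siegel modular varieties of any degree $n\ge4$.

This paper has two goals: to determine the cone spanned by $\Cz$ in complete
generality, and to prove the cone conjecture for a class of data containing
the Siegel case in every degree.

For the first goal we use the method by which Wan and Wang \cite{WW} counted
the Steinberg module in the symmetric algebra. That method is based on work of
Bendel, Nakano and Pillen \cite{BNP}, and its key formula
\cite[Proposition~2.5]{WW} is credited there to Pillen. One filters the
coordinate ring of $G$ by tensor products of an induced module with a
Frobenius twist of another. Tensoring with the Steinberg module turns the
twisted factor into an induced module, and the problem becomes a count in
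characteristic zero. We extend this formula from the classifying stack of
$G(\F_q)$ to every stack of $G$-zips (Proposition~\ref{prop:St}). The
Steinberg module moves weights by a bounded amount, so it does not affect the
cone once the latter is known to be closed. Closedness follows from the finite
generation of the ring of forms on the stack, which was conjectured in
\cite{K1} and which we deduce from a theorem of Grosshans
(Proposition~\ref{prop:fg}). The resulting description is
Theorem~\ref{thm:zip}.

For the second goal we show that the \emph{value} of a form on $X$ at a point
of the open stratum satisfies the weight inequalities known for forms on the
stack (Theorem~\ref{thm:value}). The product of the $L(\F_q)$-translates of
this single value is then a form on the stack, which proves the conjecture
(Theorem~\ref{thm:cone}). Such norms were used in \cite{K1,IK2}. The
inequalities are proved by descending through the strata of the flag space, a
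technique due to Goldring and Koskivirta \cite{GK1,GK4}. Our descent follows a
function that vanishes along one chosen divisor and may have poles along all
the others. It requires $q\ge3$ and the condition (T) of
Section~\ref{sec:prelim}, and we do not prove the cone conjecture without
them.

Section~\ref{sec:prelim} collects the facts we need on good filtrations and
$G$-zips. The cone of the stack is determined in Section~\ref{sec:zip}, and
the cone conjecture is treated in Section~\ref{sec:cone}.
Section~\ref{sec:Shimura} contains the applications to Shimura varieties and
two open problems.

\section{The preliminaries}\label{sec:prelim}

\subsection{Reductive groups and good filtrations}

Let $k=\ov\F_p$ and $q=p^r$. Let $G$ be a connected reductive group over $k$,
defined over $\F_q$, with Frobenius map $\varphi$. Fix a $\varphi$-stable
maximal torus and Borel subgroup $T\subset B$, and let $B^+$ be the opposite
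Borel subgroup. The roots of $B$ are taken to be negative. We write $\Phi$,
$\Pi$, $W$ and $w_0$ for the roots, the simple roots, the Weyl group and its
longest element. The map $\varphi$ acts on $X_*(T)$ as $q\sigma$, with
$\sigma$ of finite order. We let $\sigma$ act on $X^*(T)$ so as to preserve
the pairing; thus $\nu\circ\varphi=q\sigma^{-1}\nu$.

For $K\subset\Pi$, let $\Phi_K$ and $W_K$ be the corresponding root system and
Weyl group, and $w_K$ the longest element of $W_K$. The minimal
representatives of $W/W_K$ and of $W_K\backslash W$ form the sets $W^K$ and
${}^KW$.

Fix a dominant cocharacter $\mu$. Let $L$ be its centralizer and $I$ the set
of simple roots of $L$. For an $L$-dominant weight $\la$, put
$\na(\la)={\rm ind}_{B\cap L}^L\la$. Induced modules of other groups will
carry a subscript. We use the following facts from
\cite[II.3.19 and II.4]{J}.

\begin{lem}\label{lem:good}
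(1) Tensor products of modules with good filtrations have good filtrations. If
$N$ has a good filtration, then $H^i(L,N)=0$ for $i>0$, and
$\dim(N\otimes\na(-w_I\nu))^L=[N:\na(\nu)]$.

(2) The $G\times G$-module $k[G]$ has a good filtration with one factor
$\na_G(-w_0\nu)\boxtimes\na_G(\nu)$ for each $G$-dominant weight $\nu$.

(3) Let $\rho$ be the half sum of the positive roots of $L$, and let
$\St=\na((q-1)\rho)$ be the Steinberg module. Then
$\St\otimes\na(\nu)^{(r)}\cong\na((q-1)\rho+q\nu)$.
\end{lem}

When necessary, $\St$ is regarded as a module for a finite central cover of
$L$. Passing to such a cover does not change the cohomology of $L$-modules.
Set
$$
c(\la,\la';\la'')=[\na(\la)\otimes\na(\la'):\na(\la'')].
$$
This is a tensor product multiplicity for the complex group with the root
datum of $L$. The triples for which it is positive are closed under addition.

\begin{lem}[\cite{Gr,Do}]\label{lem:GD}
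Let $H$ be a connected reductive group and $U$ the unipotent radical of a
parabolic subgroup.

(1) If $H$ acts rationally on a finitely generated commutative $k$-algebra
$R$, then $R^U$ is finitely generated.

(2) Taking $U$-invariants preserves short exact sequences of modules with good
filtrations. If the roots of $U$ are positive (resp.\ negative), it sends an
induced module of $H$ to the induced module of the Levi factor with the same
highest (resp.\ lowest) weight.
\end{lem}

\subsection{The stack of $G$-zips}

Put $P=LB$, $Q=\varphi(LB^+)$ and $M=\varphi(L)$. Denote by a bar the
projections $P\to L$ and $Q\to M$. The group
$$
E=\{(x,y)\in P\times Q\mid \bar y=\varphi(\bar x)\}
$$
acts on $G$ by $g\mapsto xgy^{-1}$, and the stack of $G$-zips is
$\cZ=[E\backslash G]$. A finite dimensional $L$-module $V$ defines a vector
bundle $\cV(V)$ on $\cZ$. Its sections are the morphisms $f:G\to V$ with
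$f(xgy^{-1})=\bar xf(g)$. Put $\cV_\la=\cV(\na(\la))$. For a scheme $X$ over
$\cZ$, define
$$
\Cz=\{\la\mid H^0(\cZ,\cV_\la)\ne0\},\qquad
C_X=\{\la\mid H^0(X,\cV_\la)\ne0\}.
$$
We write $\langle C\rangle$ for the set of weights having a positive multiple
in $C$. The cone conjecture is the equality
$\langle C_X\rangle=\langle\Cz\rangle$. We shall prove it under the following
condition, which is not used in Section~\ref{sec:zip}:
\begin{equation}\tag{T}
\mu\text{ is minuscule, and }\ \sigma\alpha=\alpha=-w_0\alpha\
\text{ for all }\alpha\in\Pi\setminus I.
\end{equation}
It implies $M=L$. Put $z=w_Iw_0$. For an $L$-module $V$, let $V_{\le0}$ be the
sum of the weight spaces $V_\chi$ with $\langle\chi,\alpha^\vee\rangle\le0$
for all $\alpha\in\Pi\setminus I$.

\begin{lem}\label{lem:zip}
Assume {\rm(T)}.

(1) {\rm\cite{PWZ}} Every $E$-orbit in $G$ contains an element
$\dot w\dot z^{-1}$ with $w\in W^I$. The orbit of $1$ is open.

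(2) {\rm\cite{K1,IK1}} Evaluation at $1$ identifies $H^0(\cZ,\cV(V))$ with
$V^{L(\F_q)}\cap V_{\le0}$.
\end{lem}

We also need He's theorem on partial conjugation.

\begin{lem}[{\cite[Section~3]{He}}]\label{lem:He}
Let $K,K^*\subset\Pi$, and let $\psi:W_K\to W_{K^*}$ be an isomorphism
preserving simple reflections. Consider the moves $w\mapsto tw\psi(t)$, with
$t$ a simple reflection of $W_K$, that do not increase the length. By such
moves every $w\in W$ can be brought to the form $xv$, where $v\in{}^KW$ and
$x\in W_{K'}$ for a subset $K'\subset K$ with $v\psi(W_{K'})=W_{K'}v$.
\end{lem}

\section{The Steinberg module and the cone of the stack}\label{sec:zip}

In this section $G$, $\mu$ and $q$ are arbitrary.

\subsection{A dimension formula}

Let $R=k[G]^{R_uP\times R_uQ}$, on which $L$ acts through
$l\mapsto(l,\varphi(l))$. By the definition of $E$,
\begin{equation}\label{eq:H0}
H^0(\cZ,\cV(V))=(R\otimes V)^L.
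\end{equation}
By Lemma~\ref{lem:good}(2) and Lemma~\ref{lem:GD}(2), the $L$-module $R$ has
an exhaustive ascending filtration with one factor
\begin{equation}\label{eq:factor}
\na(-w_I\nu)\otimes\varphi^*\na_M(\nu)\cong
\na(-w_I\nu)\otimes\na(\sigma^{-1}\nu)^{(r)}
\end{equation}
for each $G$-dominant weight $\nu$. For $G=GL_n$ and $\mu=0$, the next
statement is equivalent to \cite[Proposition~2.5]{WW}.

\begin{prop}\label{prop:St}
Let $N$ be a finite dimensional module with a good filtration, such that
$\St\otimes N$ is an $L$-module. Then
$$
\dim H^0(\cZ,\cV(\St\otimes N))=
\sum_\nu\big[N\otimes\na((q-1)\rho+q\sigma^{-1}\nu):\na(\nu)\big],
$$
where $\nu$ runs over the $G$-dominant weights.
\end{prop}

\begin{proof}
By \eqref{eq:factor} and Lemma~\ref{lem:good}(3), the module
$R\otimes\St\otimes N$ is filtered with factors
$$
\na(-w_I\nu)\otimes\na((q-1)\rho+q\sigma^{-1}\nu)\otimes N.
$$
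By Lemma~\ref{lem:good}(1), such a factor has no higher cohomology, and the
dimension of its invariants is the term indexed by $\nu$. Since $q>1$, only
finitely many terms are nonzero. Now apply \eqref{eq:H0}.
\end{proof}

\subsection{The cone spanned by $\Cz$}

\begin{prop}\label{prop:fg}
The ring $\bigoplus_\la H^0(\cZ,\cV_\la)$ is a finitely generated $k$-algebra,
and $\Cz$ is a finitely generated monoid.
\end{prop}

\begin{proof}
By \eqref{eq:H0}, the ring is $(R\otimes\bigoplus_\la\na(\la))^L$. Here
$\bigoplus_\la\na(\la)=k[L]^{R_u(B\cap L)}$, so both tensor factors are
finitely generated by Lemma~\ref{lem:GD}(1). As $L$ is reductive, so is the
ring of invariants. It is a graded domain, and hence $\Cz$ is generated by the
degrees of a set of homogeneous generators.
\end{proof}

\begin{thm}\label{thm:zip}
An $L$-dominant weight $\la$ lies in $\langle\Cz\rangle$ if and only if there
are an integer $m\ge1$ and a $G$-dominant weight $\nu$ such that
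$$
c(m\la,\,q\sigma^{-1}\nu;\,\nu)>0.
$$
\end{thm}

\begin{proof}
Suppose that $m\la\in\Cz$. By \eqref{eq:H0}, the tensor product of $\na(m\la)$
with one of the modules \eqref{eq:factor} has a nonzero invariant. Pulling
back functions by $\varphi$ embeds $\varphi^*\na_M(\nu)$ in
$\na(q\sigma^{-1}\nu)$. So $c(m\la,q\sigma^{-1}\nu;\nu)>0$ by
Lemma~\ref{lem:good}(1).

For the converse we may assume $m=1$. We have $c((q-1)\rho,(q-1)\rho;0)>0$,
and therefore
$$
c\big(j\la+(q-1)\rho,\ (q-1)\rho+jq\sigma^{-1}\nu;\ j\nu\big)>0
\qquad\text{for all }j\ge1.
$$
By Proposition~\ref{prop:St}, the bundle attached to
$\St\otimes\na(j\la+(q-1)\rho)$ has a nonzero section. This module has a good
filtration whose factors have the form $\na(j\la+\eta)$, with $\eta-(q-1)\rho$
a weight of $\St$. Hence $j\la+\eta_j\in\Cz$ for a bounded sequence
$(\eta_j)$. So $\la$ lies in the closure of the real cone spanned by $\Cz$. By
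Proposition~\ref{prop:fg} that cone is rational polyhedral, and thus
$\la\in\langle\Cz\rangle$.
\end{proof}

\section{The cone conjecture}\label{sec:cone}

Throughout this section we assume (T) and $q\ge3$. Let $X$ be a connected
projective $k$-scheme with a smooth surjective morphism to $\cZ$. Then $X$ is
smooth and irreducible. The morphism is given by an $E$-torsor
$\tilde X\to X$ and a smooth equivariant map $\pi:\tilde X\to G$. A section of
$\cV(V)$ on $X$ is an equivariant map $\tilde X\to V$.

\subsection{The flag space}

We recall the flag space of \cite{GK1,GK2}. Let $E'=E\cap(B\times G)$ and
$Y=E'\backslash\tilde X$. Then $Y\to X$ is a bundle with fibre $L/B_L$, where
$B_L=B\cap L$. Since ${}^zB=B_LR_uQ$, we have $E'\subset B\times{}^zB$. For
$w\in W$ put
$$
Y_w=E'\backslash\pi^{-1}(B\dot wB\dot z^{-1}),\qquad e=\dim X-\dim G/P.
$$
The map $\pi$ is smooth and Schubert varieties are normal \cite[II.14]{J}. So
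the closure $\ov Y_w=\bigcup_{v\le w}Y_v$ is normal, of pure dimension
$e+\ell(w)$. In particular its irreducible components are disjoint. If
$v\le w$, a component of $\ov Y_v$ that meets a component $Z$ of $\ov Y_w$ is
therefore contained in $Z$.

The fibres of $Y\to X$ are described as follows. Lift $x\in X$ to
$\tilde X$, and let $g$ be the image of the lift in $G$. A point $lB_L$ over
$x$ gives two Borel subgroups
$$
\mathcal B={}^lB,\qquad F\mathcal B={}^{g\varphi(l)\dot z}B,
$$
and it lies in $Y_w$ if and only if their relative position is $w$. The map
$F$ is a bijection from the Borel subgroups of $P$ to those of ${}^gQ$. It
changes relative positions by the automorphism $\psi(u)=z^{-1}\sigma(u)z$ of
$W_I$, which preserves simple reflections.

By (T) we have ${}^{z^{-1}}Q=P$. By the Lang--Steinberg theorem,
$P\dot z^{-1}$ is then a single $E$-orbit. It defines a closed subscheme
$X_{\min}\subset X$ of dimension $e$, whose preimage in $Y$ is
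$\bigcup_{u\in W_I}Y_u$.

\begin{lem}\label{lem:meet}
Every component $Z$ of $\ov Y_z$ meets $Y_1$.
\end{lem}

\begin{proof}
The set $B\cdot{}^zB$ lies in the $E$-orbit of $1$. For $g=1$ the fibre of
$Y_z$ is defined by $l^{-1}\varphi(l)\in B_L$, so it is finite. As
$\dim Z=\dim X$, the proper map $Z\to X$ is surjective. Hence $Z$ contains a
point $y\in Y_u$, with $u\in W_I$, over a point $x\in X_{\min}$.

For this $x$ take $g=\dot z^{-1}$. The fibre of $\ov Y_u$ over $x$ is the
image in $L/B_L$ of the preimage of $\ov{B_L\dot uB_L}$ under the Lang map
$l\mapsto l^{-1}\dot z^{-1}\varphi(l)\dot z$. This map is finite \'etale. So
each connected component of the preimage maps onto $\ov{B_L\dot uB_L}$, which
contains $B_L$. Thus the connected component of the fibre through $y$ meets
$Y_1$, and it lies in $Z$.
\end{proof}

A character $\chi$ of $T$ defines a line bundle $\cL_\chi$ on $Y$ through
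$E'\to B\to T$. Let $\tau_w=wz^{-1}\sigma$, acting on $X_*(T)_{\mathbb Q}$. It
has finite order, so $1-q\tau_w$ is invertible. For a root $\beta$ put
\begin{equation}\label{eq:gamma}
\ga_{w,\beta}=(1-q\tau_w)^{-1}w\beta^\vee
=-\sum_{i\ge0}q^{-i-1}\tau_w^{-i}\sigma^{-1}z\beta^\vee.
\end{equation}
Call $\chi$ \emph{divisible} if for every $w$ it has the form
$\eta\circ(1-q\tau_w)$ with $\eta\in X^*(T)$. Every character has a divisible
positive multiple. A \emph{lower neighbour} of $w$ is an element $w'<w$ of
length $\ell(w)-1$. The following sections are those used in \cite{GK2}.

\begin{lem}\label{lem:h}
For divisible $\chi$, the bundle $\cL_\chi$ has a nowhere vanishing section
$h_{w,\chi}$ on $Y_w$ with the following property. If $ws_\beta$ is a lower
neighbour of $w$, with $\beta>0$, then $h_{w,\chi}$ has order
$-\langle\chi,\ga_{w,\beta}\rangle$ along every component of
$\ov Y_{ws_\beta}$.
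\end{lem}

\begin{proof}
Write $\chi=\eta\circ(1-q\tau_w)$. Consider the function
$ut\dot wu'\dot z^{-1}\mapsto\eta(t)$ on $B\dot wB\dot z^{-1}$, where $t\in T$
and $u,u'\in R_uB$. An element of $E'$ with image $a\in T$ multiplies $t$ by
$a\cdot({}^{wz^{-1}}\varphi(a))^{-1}$, so it multiplies the function by
$\chi(a)$. By Chevalley's formula \cite{Ch}, the order of the function along
the cell of $ws_\beta$ is $-\langle\eta,w\beta^\vee\rangle$. Now pull back by
the smooth map $\pi$.
\end{proof}

\subsection{A degree function}

Fix a rational inner product on $X_*(T)_{\mathbb Q}$ invariant under $W$ and
$\sigma$. Let $\chi_0$ be a divisible character that is a positive multiple of
$-(\mu,\cdot\,)$. It extends to $L$, so $\cL_{\chi_0}$ is the pullback of a
line bundle $\omega$ on $X$. Let $H$ be an ample line bundle on $X$. For an
irreducible closed subset $Z\subset Y$ of dimension $e+j$, with $j\ge0$, put
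$$
\deg Z=(\omega^j\cdot H^e\cdot Z).
$$
This number is zero unless $Z\to X$ is generically finite onto its image.

\begin{lem}\label{lem:deg}
(1) We have $\deg Z\ge0$ for all $Z$.

(2) If $w\in W^I$ and a component $Z$ of $\ov Y_w$ meets $Y_1$, then
$\deg Z>0$.
\end{lem}

\begin{proof}
Let $w\in W^I$, and let $ws_\beta$ be a lower neighbour, with $\beta>0$. Then
$\beta\notin\Phi_I$, so $\sigma^{-1}z\beta$ is a negative root outside
$\Phi_I$. For every root $\epsilon$ we have
$2(\mu,\epsilon^\vee)=\langle\epsilon,\mu\rangle(\epsilon^\vee,\epsilon^\vee)$.
The coroots occurring in \eqref{eq:gamma} all have the same length, and $\mu$
is minuscule. Hence $-\langle\chi_0,\ga_{w,\beta}\rangle$ is a positive
multiple of a sum $1+\sum_{i\ge1}a_iq^{-i}$ with $|a_i|\le1$, and is therefore
positive. So $h_{w,\chi_0}$ is regular on $\ov Y_w$, and its zero locus is
$\ov Y_w\setminus Y_w$.

(1) Let $C\subset X$ be an irreducible curve. By Lemma~\ref{lem:zip}(1), for
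some $w\in W^I$ there is an irreducible curve in $\ov Y_w$ that meets $Y_w$
and maps onto $C$. The section $h_{w,\chi_0}$ shows that
$(\omega\cdot C)\ge0$. Thus $\omega$ is nef, and intersection numbers of nef
line bundles are nonnegative.

(2) We use induction on $\ell(w)$. The map $Y_1\to X$ is finite, which settles
the case $w=1$. Otherwise, the section $h_{w,\chi_0}$ expresses $\deg Z$ as a
combination, with positive coefficients, of the degrees of the components of
$Z\setminus Y_w$. Choose a simple reflection $t$ with $tw<w$. Then
$tw\in W^I$, and the component of $\ov Y_{tw}$ through a point of $Z\cap Y_1$
is among those components. It has positive degree by induction, and we conclude
by (1).
\end{proof}

\subsection{Functions vanishing along one divisor}

Fix $\alpha\in\Pi\setminus I$, and put $s=s_\alpha$ and $\theta=w_I\alpha$. As
$\mu$ is minuscule, $\theta$ is the highest root of the irreducible component
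of $\Phi$ containing $\alpha$. By (T), $\sigma\theta=\theta$ and
$z\alpha=-\theta$. We abbreviate
\begin{equation}\label{eq:gw}
\ga_w=\ga_{w,\alpha}=\sum_{i\ge0}q^{-i-1}\tau_w^{-i}\theta^\vee.
\end{equation}
If $w\alpha=-\theta$, then $\tau_w$ fixes $\theta^\vee$. Hence
\begin{equation}\label{eq:fixed}
\ga_w=\theta^\vee/(q-1)\qquad\text{whenever }w\alpha=-\theta.
\end{equation}

Suppose that $ws<w$, and put $Y_w^+=Y_w\cup Y_{ws}$. This is a smooth open
subset of $\ov Y_w$. For a component $Z$ of $\ov Y_w$, we call the pair
$(w,Z)$ \emph{exceptional} if some nonzero regular function on $Z\cap Y_w^+$
vanishes on $Z\cap Y_{ws}$. Such a function is called a \emph{witness}. Our
aim is to show that no pair $(z,Z)$ is exceptional.

\begin{lem}\label{lem:descent}
Let $(w,Z)$ be exceptional, with witness $\phi$. Let $w'=s_\delta w$, with
$\delta>0$, be a lower neighbour of $w$ such that $w's<w'$. Let $Z'\subset Z$
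be a component of $\ov Y_{w'}$, and put $m=\ord_{Z'}\phi$. If
$m\langle\delta,\ga_{w'}\rangle\le0$, then $(w',Z')$ is exceptional.
\end{lem}

\begin{proof}
Since $w'\ne ws$, we have $\delta\ne\pm w\alpha$. Choose a character $\eta$
with $\langle\eta,w\alpha^\vee\rangle=0$ and
$N=\langle\eta,\delta^\vee\rangle>0$, such that $\chi=\eta\circ(1-q\tau_w)$ is
divisible. By Lemma~\ref{lem:h}, $h_{w,\chi}$ has order $0$ along $Y_{ws}$ and
order $N$ along $Z'$.

The set $(Z\cap Y_w^+)\cup(Z'\cap Y_{w'}^+)$ is open in $Z$, because
$w,ws,w',w's$ are the only elements $v$ with $w's\le v\le w$. By normality,
$\phi^Nh_{w,\chi}^{-m}$ is regular on this set. It is not identically zero on
$Z'$. It vanishes on $Z\cap Y_{ws}$, and hence on $Z'\cap Y_{w's}$, since
$w's\le ws$. Consider the nonzero function
$$
\phi'=(\phi^Nh_{w,\chi}^{-m})|_{Z'}\cdot h_{w',\chi}^m
$$
on $Z'\cap Y_{w'}$. From $\tau_w=s_\delta\tau_{w'}$ and
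$q\tau_{w'}\ga_{w'}=\ga_{w'}-w'\alpha^\vee$ we obtain
$$
(1-q\tau_w)\ga_{w'}=\langle\delta,\ga_{w'}\rangle\delta^\vee+w\alpha^\vee.
$$
So the order of $h_{w',\chi}^m$ along $Y_{w's}$ is
$$
-m\langle\chi,\ga_{w'}\rangle=-mN\langle\delta,\ga_{w'}\rangle\ge0.
$$
Thus $\phi'$ is a witness for $(w',Z')$.
\end{proof}

Let $K=\{\beta\in I\mid\langle\beta,\theta^\vee\rangle=0\}$. Then
$\psi(W_K)=W_{K^*}$, where $K^*$ consists of the roots in $I$ orthogonal to
$\alpha$. In particular $\psi(W_K)$ commutes with $s$. Note that
$\ell(us)=\ell(u)+1$ for all $u\in W_I$.

\begin{lem}\label{lem:conj}
Let $(w,Z)$ be exceptional, with $w\in W_Is$ and $\deg Z>0$. Then there is an
exceptional pair $(v,Z'')$ with $v\in W_Is\cap{}^KW$, $\ell(v)=\ell(w)$ and
$\deg Z''>0$.
\end{lem}

\begin{proof}
Consider a move $w'=tw\psi(t)\ne w$ as in Lemma~\ref{lem:He}. Then
$w'\in W_Is$. Suppose that $\ell(w')<\ell(w)$. Then $tw<w$ and $w\psi(t)<w$.
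So $\ov Y_w$ is a union of projective lines of type $t$ in the fibres of
$Y\to X$. This contradicts $\deg Z>0$.

Hence $\ell(w')=\ell(w)$, and $\{w,w'\}=\{ty,y\psi(t)\}$ for some $y\in W_Is$
of length $\ell(w)-1$. The lengths also add in the products $t\cdot ys$ and
$ys\cdot\psi(t)=y\psi(t)s$. We now argue as in \cite[Theorem~1.6]{DL}. For
$\mathcal B\in Y_{ty}^+$ there is a unique $\mathcal B'$ such that
$(\mathcal B,\mathcal B')$ has position $t$ and $(\mathcal B',F\mathcal B)$
has position $y$ or $ys$. The pair $(F\mathcal B,F\mathcal B')$ has position
$\psi(t)$. So $\mathcal B\mapsto\mathcal B'$ is a morphism
$$
Y_{ty}^+\longrightarrow Y_{y\psi(t)}^+
$$
over $X$, which respects the two strata on each side. It is bijective, by the
uniqueness of the corresponding factorization of $(\mathcal B',F\mathcal B')$
and the bijectivity of $F$. Both sides are smooth of the same pure dimension,
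so the morphism is finite and purely inseparable. A witness can therefore be
transported in either direction, after raising it to a power of $p$.
Corresponding components have the same dimension and the same image in $X$, so
their degrees are positive simultaneously.

We may thus assume that $w=xv$ as in Lemma~\ref{lem:He}. Then
$Z\subset\ov Y_{w_{K'}v}$. Since $W_{K'}v=v\psi(W_{K'})$, the latter is a
union of flag varieties of dimension $\ell(w_{K'})$ in the fibres of $Y\to X$.
Its image in $X$ has dimension at most $e+\ell(v)$. As $\deg Z>0$, it follows
that $x=1$.
\end{proof}

\begin{prop}\label{prop:main}
No pair $(z,Z)$ is exceptional.
\end{prop}

\begin{proof}
Suppose that $(z,Z)$ is exceptional. By Lemma~\ref{lem:meet} there is a point
$y_0\in Z\cap Y_1$. For $w\le z$, let $Z_w$ be the component of $\ov Y_w$
through $y_0$.

The stabilizer $W_\theta$ of $\theta$ is generated by simple reflections, and
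$W_\theta z$ is the set of $w$ with $w\alpha=-\theta$. Its elements satisfy
$ws<w$. We can pass from $z$ to the minimal element $w_1$ of this coset by
steps $w\mapsto s_\delta w<w$, with $\delta$ simple and orthogonal to
$\theta$. By \eqref{eq:fixed}, $\langle\delta,\ga_{s_\delta w}\rangle=0$ at
each step. So $(w_1,Z_{w_1})$ is exceptional by Lemma~\ref{lem:descent}.

The coset contains $w_Is$, so $w_1\le w_Is$. As $w_1\alpha<0$, we get
$w_1\in W_Is$. Moreover $w_1\in W^I$. Indeed, if $\beta\in K^*$, then
$w_1s_\beta$ lies in the same coset, so $w_1\beta>0$. If
$\beta\in I\setminus K^*$, then $s\beta$ is a positive root outside $\Phi_I$,
and again $w_1\beta>0$. Hence $\deg Z_{w_1}>0$ by Lemma~\ref{lem:deg}(2).

Changing notation, we now choose an exceptional pair $(w,Z)$ with
$w=us\in W_Is$ and $\deg Z>0$, for which $\ell(w)$ is minimal. By
Lemma~\ref{lem:conj} we may assume $w\in{}^KW$. Let $\phi$ be a witness. The
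rational section $h_{w,\chi_0}$ expresses $\deg Z$ as a linear combination of
the degrees of the components of $Z\setminus Y_w$. So one of these components
has positive degree.

If $u=1$, then $Z\subset Y_s^+$ and $Z$ meets $Y_1$. The function $\phi$ is
constant on the projective variety $Z$ and has a zero, which is absurd.

Let $u\ne1$. The components of $\ov Y_u$ have dimension greater than $e$ and
map into $X_{\min}$, so they have degree zero. Hence some component of
$Z\setminus Y_w^+$ has positive degree. We have
$$
\sum_D\ord_D(\phi)\deg D=0,
$$
where $D$ runs over the prime divisors of $Z$. All degrees are nonnegative,
and $\phi$ has no pole meeting $Y_w^+$. It follows that some component $Z'$ of
$Z\setminus Y_w^+$ satisfies $\deg Z'>0$ and $\ord_{Z'}\phi\le0$.

This $Z'$ is a component of $\ov Y_{w'}$ for a lower neighbour $w'\ne u$ of
$w$. So $w'\in W_Is$, and $w'=s_\delta w$ with $\delta\in\Phi_I$ positive.
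Since $w\in{}^KW$, we have $\delta\notin\Phi_K$, whence
$\langle\delta,\theta^\vee\rangle\ge1$. The roots $\tau_{w'}^{-i}\theta$ are
long, so their coroots pair with $\delta$ to at least $-2$. By \eqref{eq:gw},
$$
q\langle\delta,\ga_{w'}\rangle\ge1-\frac2{q-1}\ge0.
$$
Lemma~\ref{lem:descent} shows that $(w',Z')$ is exceptional. This contradicts
the minimality of $\ell(w)$.
\end{proof}

\subsection{The values of a section}

\begin{thm}\label{thm:value}
Let $V$ be a finite dimensional $L$-module and $f\in H^0(X,\cV(V))$. Then
$lf(\tilde x)\in V_{\le0}$ for all $\tilde x\in\pi^{-1}(1)$ and
$l\in L(\F_q)$.
\end{thm}

\begin{proof}
Fix $\alpha$ and $\theta$ as above. Let $Z$ be a component of $\ov Y_z$ on
which $f$ is nonzero, and let $\tilde Z$ be its preimage in $\tilde X$.
Consider the weights $\chi$ for which the $V_\chi$-component of
$f|_{\tilde Z}$ is nonzero. Among those with $\langle\chi,\theta^\vee\rangle$
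largest, choose $\chi$ maximal in the dominance order. As $\theta^\vee$ is
dominant, all components of weight greater than $\chi$ vanish on $\tilde Z$.
The roots of $B$ are negative, so a suitable coordinate of the
$V_\chi$-component is a nonzero section $f_\chi$ of $\cL_\chi$ on $Z$.

Choose $N\ge1$ with $N\chi$ divisible. By \eqref{eq:fixed}, $h_{z,N\chi}$ has
order $-N\langle\chi,\theta^\vee\rangle/(q-1)$ along $Y_{zs}$. If
$\langle\chi,\theta^\vee\rangle>0$, then $f_\chi^N/h_{z,N\chi}$ is a witness
for $(z,Z)$, contrary to Proposition~\ref{prop:main}.

The set $\pi^{-1}(1)$ lies over $Y_z$. It is stable under the subgroup
$L(\F_q)$ of $E$, and $f$ is equivariant. So for every $l\in L(\F_q)$, all
weights occurring in $lf(\tilde x)$ pair nonpositively with $\theta^\vee$.
Since $w_I$ has a representative in $L(\F_q)$, the same is true for
$\alpha^\vee=w_I\theta^\vee$.
\end{proof}

We can now prove the cone conjecture.

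\begin{thm}\label{thm:cone}
Assume {\rm(T)} and $q\ge3$. Let $X$ be a connected projective $k$-scheme with
a smooth surjective morphism to $\cZ$. Then $\Cz\subset C_X$ and
$|L(\F_q)|\cdot C_X\subset\Cz$. In particular
$\langle C_X\rangle=\langle\Cz\rangle$, and this cone is given by
Theorem~\ref{thm:zip}.
\end{thm}

\begin{proof}
The first inclusion holds because $X\to\cZ$ is faithfully flat. Let $f$ be a
nonzero section of $\cV_\la$ on $X$. The preimage of the open orbit is dense
in $\tilde X$, so $v=f(\tilde x)\ne0$ for some $\tilde x\in\pi^{-1}(1)$. Put
$N=|L(\F_q)|$, and form the product
$$
\prod_{l\in L(\F_q)}lv\ \in\ \na(N\la)
$$
in the domain $\bigoplus_\nu\na(\nu)$. It is nonzero and $L(\F_q)$-invariant.
It lies in $\na(N\la)_{\le0}$ by Theorem~\ref{thm:value}. So $N\la\in\Cz$ by
Lemma~\ref{lem:zip}(2).
\end{proof}

\section{The weights on Shimura varieties}\label{sec:Shimura}

\subsection{Shimura varieties of tube type}

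Let $q=p$ be odd. Let $S$ be the geometric special fibre of a Shimura variety
of Hodge type, at a neat level that is hyperspecial at $p$. Let $X$ be a smooth
projective toroidal compactification \cite{MP}, with $X=S$ if $S$ is proper.
Zhang's morphism $S\to\cZ$ is smooth \cite{Zh}, and it is surjective on each
connected component (cf.\ \cite{GK1,GK3}). It extends to $X$ by \cite{GK2},
and the extension is smooth by \cite{An}. If the boundary of the minimal
compactification has codimension at least two, then $C_S=C_X$ by Koecher's
principle \cite{LS}. Theorem~\ref{thm:cone}, applied to the components of $X$,
gives the following.

\begin{cor}\label{cor:Sh}
If {\rm(T)} holds, then $\langle C_X\rangle=\langle\Cz\rangle$.
\end{cor}

The condition $-w_0\alpha=\alpha$ in (T) says that the Hermitian symmetric
domain is of tube type. So (T) holds for every such domain when $G$ is split
at $p$. It holds at all odd primes of good reduction for the Siegel modular
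varieties, and for the Shimura varieties of the groups ${\rm GSpin}(n,2)$,
$n\ge3$, and ${\rm GU}(n,n)$ over $\mathbb Q$.

\subsection{Siegel modular forms}

Let $n\ge2$. Let $\mathcal A_n$ be the moduli space over $k$ of principally
polarized abelian varieties of dimension $n$, with a full level structure of
level at least $3$ and prime to $p$. For integers
$\kappa_1\ge\cdots\ge\kappa_n$, let $\mathbb E^\kappa$ be obtained from the
Hodge bundle $\mathbb E$ by means of the $GL_n$-module $\na(\kappa)$.

\begin{thm}\label{thm:Siegel}
Let $p$ be odd. Then $H^0(\mathcal A_n,\mathbb E^{m\kappa})\ne0$ for some
$m\ge1$ if and only if $\kappa_1,\ldots,\kappa_n$ are the eigenvalues of
$pAA^*-A^*A$ for some $A\in M_n(\mathbb C)$.
\end{thm}

\begin{proof}
Here $G={\rm GSp}_{2n}$, $\sigma=1$ and $L=GL_n\times\mathbb G_m$. In
Theorem~\ref{thm:zip} the factor $\mathbb G_m$ only determines the similitude
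component of $\nu$, so we may ignore it. The Hodge bundle corresponds to the
dual of the standard module. Thus $\mathbb E^\kappa=\cV_\la$ with
$\la=(-\kappa_n,\ldots,-\kappa_1)$. A weight $\nu$ is $G$-dominant if and only
if $\nu_1\ge\cdots\ge\nu_n\ge0$.

For $GL_n$, we have $c(\la,\la';\la'')>0$ if and only if there are Hermitian
matrices with spectra $\la$ and $\la'$ whose sum has spectrum $\la''$. The
real triples of such spectra form a rational polyhedral cone. (These results
of Klyachko and Knutson--Tao are presented in \cite{Fu}.) By
Corollary~\ref{cor:Sh} and Theorem~\ref{thm:zip}, the first condition of the
theorem therefore holds if and only if $\la$ is the spectrum of $C-pC'$ for
positive semidefinite matrices $C,C'$ with equal spectra. These pairs are
exactly the pairs $(A^*A,AA^*)$.
\end{proof}

\begin{rem}
The identity matrix gives the weight of the Hasse invariant. A weighted shift
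matrix gives the spectrum
$$
\{pa_1,\ pa_2-a_1,\ \ldots,\ pa_{n-1}-a_{n-2},\ -a_{n-1}\},\qquad a_i\ge0.
$$
For $n=3$ one finds in this way $(p,0,-1)$, $(p^2+p,-1,-1)$ and
$(p^2,p^2,-p-1)$. These weights and $(1,1,1)$ span the cone obtained in
\cite{K1,GK3}.
\end{rem}

\begin{rem}
Theorem~\ref{thm:value} also restricts individual weights. Let $f$ be a
nonzero section of ${\rm Sym}^j\mathbb E\otimes(\det\mathbb E)^{-d}$ on
$\mathcal A_n$, with $d>0$. Its value at a point of $\pi^{-1}(1)$ is a form of
degree $j$ in $n$ variables. By the theorem, this form is divisible by the
$d$th power of every nonzero $\F_p$-rational linear form. Hence
$j\ge d(p^n-1)/(p-1)$.
\end{rem}

\subsection{Some open problems}

Theorem~\ref{thm:zip} gives an explicit candidate for $\langle C_X\rangle$ for
every Shimura variety of Hodge type. Our proof of
Proposition~\ref{prop:main}, however, uses (T) in an essential way.

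\begin{question}
Does an analogue of Theorem~\ref{thm:value} hold for unitary groups of
arbitrary signature, and for Hilbert--Siegel varieties at primes that are not
totally split?
\end{question}

The cone in Theorem~\ref{thm:Siegel} is a projection of a cone defined by
Horn's inequalities, so it can be computed for any given $n$ and $p$.

\begin{question}
What are the facets of this cone for general $n$?
\end{question}

\begin{thebibliography}{PWZ}

\bibitem[An]{An} F.~Andreatta, \emph{On two mod $p$ period maps: Ekedahl--Oort
and fine Deligne--Lusztig stratifications}, Math. Ann. {\bf 385} (2023).

\bibitem[BNP]{BNP} C.~Bendel, D.~Nakano and C.~Pillen, \emph{On the vanishing
ranges for the cohomology of finite groups of Lie type}, arXiv:0906.0026.

\bibitem[Ch]{Ch} C.~Chevalley, \emph{Sur les d\'ecompositions cellulaires des
espaces $G/B$}, Proc. Sympos. Pure Math. {\bf 56}, Part 1, AMS, 1994.

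\bibitem[DL]{DL} P.~Deligne and G.~Lusztig, \emph{Representations of reductive
groups over finite fields}, Ann. of Math. {\bf 103} (1976).

\bibitem[DK]{DK} F.~Diamond and P.~Kassaei, \emph{Minimal weights of Hilbert
modular forms in characteristic $p$}, Compos. Math. {\bf 153} (2017).

\bibitem[Do]{Do} S.~Donkin, \emph{Invariants of unipotent radicals}, Math. Z.
{\bf 198} (1988).

\bibitem[Fu]{Fu} W.~Fulton, \emph{Eigenvalues, invariant factors, highest
weights, and Schubert calculus}, Bull. Amer. Math. Soc. {\bf 37} (2000).

\bibitem[GK1]{GK1} W.~Goldring and J.-S.~Koskivirta, \emph{Automorphic vector
bundles with global sections on $G$-Zip$^{\mathcal Z}$-schemes}, Compos. Math.
{\bf 154} (2018).

\bibitem[GK2]{GK2} W.~Goldring and J.-S.~Koskivirta, \emph{Strata Hasse
invariants, Hecke algebras and Galois representations}, Invent. Math.
{\bf 217} (2019).

\bibitem[GK3]{GK3} W.~Goldring and J.-S.~Koskivirta, \emph{Divisibility of mod
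$p$ automorphic forms and the cone conjecture for certain Shimura varieties of
Hodge-type}, preprint, 2022.

\bibitem[GK4]{GK4} W.~Goldring and J.-S.~Koskivirta, \emph{Griffiths--Schmid
conditions for automorphic forms via characteristic $p$}, preprint, 2022.

\bibitem[Gr]{Gr} F.~Grosshans, \emph{The invariants of unipotent radicals of
parabolic subgroups}, Invent. Math. {\bf 73} (1983).

\bibitem[He]{He} X.~He, \emph{Minimal length elements in some double cosets of
Coxeter groups}, Adv. Math. {\bf 215} (2007).

\bibitem[IK1]{IK1} N.~Imai and J.-S.~Koskivirta, \emph{Automorphic vector
bundles on the stack of $G$-zips}, Forum Math. Sigma {\bf 9} (2021).

\bibitem[IK2]{IK2} N.~Imai and J.-S.~Koskivirta, \emph{Weights of mod $p$
automorphic forms and partial Hasse invariants}, with an appendix by
W.~Goldring, preprint, 2022.

\bibitem[J]{J} J.~C.~Jantzen, \emph{Representations of algebraic groups},
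second edition, AMS, 2003.

\bibitem[K1]{K1} J.-S.~Koskivirta, \emph{Automorphic forms on the stack of
$G$-zips}, Results Math. {\bf 74} (2019).

\bibitem[K2]{K2} J.-S.~Koskivirta, \emph{A vanishing theorem for vector-valued
Siegel automorphic forms in characteristic $p$}, preprint, 2023.

\bibitem[LS]{LS} K.-W.~Lan and B.~Stroh, \emph{Nearby cycles of automorphic
\'etale sheaves, II}, in: Cohomology of arithmetic groups, Springer, 2018.

\bibitem[MP]{MP} K.~Madapusi Pera, \emph{Toroidal compactifications of
integral models of Shimura varieties of Hodge type}, Ann. Sci. \'Ec. Norm.
Sup\'er. {\bf 52} (2019).

\bibitem[PWZ]{PWZ} R.~Pink, T.~Wedhorn and P.~Ziegler, \emph{Algebraic zip
data}, Doc. Math. {\bf 16} (2011).

\bibitem[WW]{WW} J.~Wan and W.~Wang, \emph{The $GL_n(q)$-module structure of
the symmetric algebra around the Steinberg module}, arXiv:1012.0406.

\bibitem[Zh]{Zh} C.~Zhang, \emph{Ekedahl--Oort strata for good reductions of
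Shimura varieties of Hodge type}, Canad. J. Math. {\bf 70} (2018).

\end{thebibliography}

\end{document}
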